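# Global strong solutions for an undamped nonlinearly elastic body in a viscous fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** A hyperelastic body with inertia is immersed in a Navier–Stokes fluid and coupled to it across a moving sharp interface. The body has no viscosity, and the model contains no higher gradients and no interface damping. We prove that small, sufficiently regular, compatible data generate a unique strong solution for all time, in dimensions two and three. The motion decays at any prescribed polynomial rate, and the body converges to a rigid displacement of its natural state. For a compressible fluid, the body may have any smooth shape. For an incompressible fluid, we assume a quantitative Pompeiu condition on the shape. This condition holds for all nonspherical ellipsoids and cannot be omitted, since decay fails for a ball.

## 1 Introduction

Global-in-time theories of the interaction between a fluid and a finitely-strained solid usually rely on a regularization. In the Eulerian model of Roubíček [23], which is our starting point, inertia is neglected, the solid is of Kelvin–Voigt type, and a higher-order (multipolar) viscosity keeps the velocity Lipschitz. The variational theories [3, 7, 16] include inertia, but they use a viscoelastic solid whose energy depends on the second gradient.

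The basic model of continuum mechanics has none of these terms. It couples quasilinear elastodynamics to the Navier–Stokes equations. Local existence is due to Coutand and Shkoller [9] for an incompressible fluid and to Boulakia and Guerrero [4] for a compressible one; see also [5, 17] for linear solids. Global existence is delicate even near equilibrium, because small elastic waves can develop singularities [15] and the fluid damps them only through the interface.

Small-data global solutions are known when damping is added in the solid or on the interface [14, 18, 22]. Without such damping, the closest result known to me is that of Coutand [8]. There the solid obeys the *linear* wave equation and the interface is close to a plane. For models with a fixed interface, see [2, 11, 12, 25].

We prove global existence and asymptotic stability for the fully nonlinear undamped problem (Theorem 4.4). Its main features are:

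- The stored energy is any smooth frame-indifferent function with a linearly stable natural state. The St. Venant–Kirchhoff and compressible neo-Hookean energies are included.
- The solid has inertia and **no dissipation**, and the coupling consists only of no-slip and traction balance.
- The interface is curved and moving, and the body is free to translate and rotate.
- Both compressible and incompressible fluids are treated.

Unlike [23], this is a result for small data and without gravity.

There are three difficulties. First, a viscous fluid reflects short elastic waves almost perfectly, so decay can be obtained only with a loss of derivatives, as in the heat–wave model [25]. The quasilinear energy estimate tolerates no such loss. Second, the fluid does not smooth the interface, so spatial regularity has to be propagated uniformly in time. Third, the equilibria form an infinite-dimensional family, and the deformation does not return to the identity.

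For the first difficulty we use a two-tier scheme in the manner of Guo and Tice [13]: a high-order energy stays bounded while a low-order one decays. The high-order energy contains only time derivatives, as in Dafermos and Hrusa [10]. The decay rests on the Rellich multiplier [19]. For the second we prove a spectral gap in $H^3$ for the inertia-free linearization (Lemma 4.1). This extends to the interface the damping of the density found by Matsumura and Nishida [20]. For the third we use an inequality of Łojasiewicz type and a rotated frame on each dyadic time interval.

Section 2 specifies the model. Section 3 gives its monolithic form and its energetics, and explains the role of the shape. Section 4 contains the theorem and its proof. The main notation is as follows.

| | | | |
|---|---|---|---|
| $\Omega$, $\Gamma$ | container and its boundary | $y=\mathrm{id}+u$ | deformation |
| $\Omega_S$, $\Omega_F$ | reference solid and fluid | $\xi=y^{-1}$ | return mapping |
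| $\Sigma$, $n$ | interface, normal into $\Omega_F$ | $v$, $p$ | velocity, pressure |
| $\varphi_S$, $\phi_F$ | stored energies | $e(\cdot)$ | symmetric gradient |
| $\mathbb C$, $\mathbb D$ | elastic and viscous moduli | $P$ | Piola stress |

*Table 1. Basic notation.*

## 2 The mechanical model

### 2.1 Kinematics

A fixed container $\Omega\subset\mathbb R^d$ is filled, in the reference configuration, by a solid $\Omega_S$ and a fluid $\Omega_F=\Omega\setminus\overline{\Omega}_S$. The referential density $\varrho_R$ takes the constant values $\varrho_S$ and $\varrho_F$ on these sets.

A motion $y(t,\cdot):\Omega\to\Omega$ has the return mapping $\xi=y^{-1}$ and the Eulerian velocity $v=\partial_ty\circ\xi$. Denoting the convective derivative by a dot, we have
$$\dot\xi=0,\qquad F=(\nabla\xi)^{-1},\qquad \varrho=\frac{\varrho_R\circ\xi}{\det F}.\tag{2.1}$$

### 2.2 Hyperelastic solids

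In $y(t,\Omega_S)$ we require
$$\varrho\dot v=\operatorname{div}T_S,\qquad T_S=\frac{\varphi_S'(F)F^\top}{\det F}.\tag{2.2}$$
This is a quasilinear hyperbolic system when $F$ is close to a rotation. We write $\mathbb C=\varphi_S''(\mathbb I)$.

### 2.3 Viscous fluids

In $y(t,\Omega_F)$ we require
$$\varrho\dot v=\operatorname{div}T_F,\qquad T_F=-p\,\mathbb I+\mathbb De(v),\qquad \mathbb De=2\mu e+\lambda(\operatorname{tr}e)\mathbb I,\tag{2.3}$$
together with one of the two laws
$$\textbf{(C)}\quad p=-\phi_F'(\det F),\qquad\qquad\textbf{(I)}\quad\det F=1.$$
Case (C) is a barotropic compressible fluid, and case (I) is an incompressible one. In case (I) we put $\phi_F=0$.

### 2.4 Fluid-solid interaction

Across the moving interface $y(t,\Sigma)$, the velocity and the traction are continuous. On $\Gamma$ we impose $v=0$.

## 3 A monolithic formulation and its energetics

We pull the system back by $y=\mathrm{id}+u$ and keep the letter $p$ for the pulled-back pressure. Put $\mathbb V(F)G=\mathbb D\,\mathrm{sym}(GF^{-1})\operatorname{Cof}F$ and
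$$P=\begin{cases}\varphi_S'(\nabla y)&\text{in }\Omega_S,\\ -p\operatorname{Cof}\nabla y+\mathbb V(\nabla y)\nabla\partial_tu&\text{in }\Omega_F.\end{cases}\tag{3.1}$$
The whole problem then becomes $u(t)\in H^1_0(\Omega;\mathbb R^d)$ and
$$\int_\Omega\varrho_R\,\partial_t^2u\cdot\psi+P:\nabla\psi\;dX=0\qquad\text{for all }\psi\in H_0^1(\Omega;\mathbb R^d),\tag{3.2}$$
with (C) or (I) imposed for $F=\nabla y$ in $\Omega_F$. If $\|\nabla u\|_\infty$ is small, then $y(t)$ is a bi-Lipschitz map of $\Omega$ onto itself, and the two formulations are equivalent.

Let $\mathscr W=\int_{\Omega_S}\varphi_S(\nabla y)+\int_{\Omega_F}\phi_F(\det\nabla y)$. Testing (3.2) by $\partial_tu$ gives
$$\frac{d}{dt}\Big(\int_\Omega\frac{\varrho_R}2|\partial_tu|^2+\mathscr W\Big)+\int_{\Omega_F}\mathbb V(\nabla y)\nabla\partial_tu:\nabla\partial_tu=0.\tag{3.3}$$

**Remark 3.1 (Ambient pressure).** Adding $p_0(\det F-1)$ to both stored energies does not change (3.2), because $\operatorname{div}\operatorname{Cof}\nabla y=0$. We may therefore measure stresses relative to a constant equilibrium pressure, and we shall do so.

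**Remark 3.2 (Pressure waves).** In case (I), a spatially constant pressure $p(t)$ causes no dissipation. It can accompany undamped oscillations of the body, as observed in [2, 11]. We exclude these oscillations by the following condition: there are $c>0$ and $M\in\mathbb N$ such that
$$\max_{|\mathbf k|=R}\Big|\int_{\Omega_S}e^{i\mathbf k\cdot X}dX\Big|\ge c\,(1+R)^{-M}\qquad\text{for all }R\ge0.\tag{3.4}$$
Mere positivity of the left-hand side is the classical Pompeiu property. It fails for balls.

Some such condition is necessary for decay. Let $\Omega_S$ and $\Omega$ be concentric balls, let $\varphi_S(RFR^\top)=\varphi_S(F)$ for $R\in\mathrm O(d)$, and take radial data supported inside $\Omega_S$. By the uniqueness proved below, a small solution stays radial. A radial solenoidal field that vanishes on $\Gamma$ is zero. Hence the fluid stays at rest, and by (3.3) the energy is constant.

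**Remark 3.3 (Shapes satisfying (3.4)).** The left-hand side of (3.4) is continuous in $R$. It is thus enough to check positivity and a lower bound for large $R$.

(a) *Every nonspherical ellipsoid satisfies (3.4).* The integral has the modulus of a constant multiple of $r^{-d/2}J_{d/2}(r)$, where $r$ runs through an interval $[aR,bR]$ with $a<b$. The zeros of the Bessel function are isolated, and its asymptotics give the lower bound $cR^{-(d+1)/2}$ for large $R$.

(b) Let $\Sigma$ be diffeomorphic to a sphere and not real-analytic. Suppose there is a direction $\theta_0$ such that the points of $\Sigma$ with normal $\pm\theta_0$ have nonzero Gaussian curvature, and no two of them lie on a line parallel to $\theta_0$. *Then (3.4) holds.*

Positivity is the theorem of Williams [24]: a Lipschitz body of this topological type without the Pompeiu property has an analytic boundary. For $\theta$ near $\theta_0$, let $x_j(\theta)$ be the points with normal $\pm\theta$. Stationary phase gives
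$$\int_{\Omega_S}e^{iR\theta\cdot X}dX=R^{-(d+1)/2}\Big(\sum_jc_j(\theta)e^{iR\theta\cdot x_j(\theta)}+O(1/R)\Big),\qquad c_j\neq0.$$
The spherical gradient of $\theta\cdot x_j(\theta)$ is the projection of $x_j(\theta)$ onto $\theta^\perp$, and these projections are distinct. So the cross terms tend to zero when the squared modulus is averaged over $\theta$ near $\theta_0$. This gives the lower bound.

The hypotheses of (b) can be achieved by an arbitrarily small $C^\infty$-perturbation of any smooth body diffeomorphic to a ball. Choose $\theta_0$ by Sard's theorem, translate slightly the neighbourhoods of the finitely many points $x_j$, and add a non-analytic bump.

## 4 Global existence and decay

Our assumptions are:

- **(4.1a)** $d\in\{2,3\}$. The sets $\Omega$, $\Omega_S$, $\Omega_F$ are bounded, connected and smooth, and $\overline\Omega_S\subset\Omega$.
- **(4.1b)** $\varphi_S\in C^\infty(\mathrm{GL}^+(d))$ satisfies $\varphi_S(QF)=\varphi_S(F)$ for $Q\in\mathrm{SO}(d)$, $\varphi_S(\mathbb I)=0$ and $\varphi_S'(\mathbb I)=0$. The tensor $\mathbb C$ is positive definite on symmetric matrices.
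- **(4.1c)** $\varrho_S,\varrho_F,\mu>0$ and $2\mu+d\lambda>0$.
- **(4.1d)** In case (C), $\phi_F\in C^\infty(0,\infty)$ and $\phi_F(1)=\phi_F'(1)=0<\phi_F''(1)$. In case (I), $\mathbb C$ is isotropic and (3.4) holds.

In case (C) we put $M=0$. By (4.1b), $\mathbb CG$ depends only on $\mathrm{sym}\,G$.

We write $\|\cdot\|_{j,S}$ and $\|\cdot\|_{j,F}$ for the norms of $H^j(\Omega_S)$ and $H^j(\Omega_F)$, and $\|\cdot\|_j$ for their sum. Let
$$\mathcal Y=\{w\in H^1_0(\Omega;\mathbb R^d):\ \|w\|_3<\infty\}.$$
Let $\mathcal Z$ be the space of functionals $\psi\mapsto\int_\Omega f_0\cdot\psi+G:\nabla\psi$ on $H_0^1$, normed by the infimum of $\|f_0\|_1+\|G\|_2$ over all such representations. On each phase, $H^2$ is an algebra embedded in $L^\infty$, on which smooth functions act smoothly.

We use four standard facts.

**(F1) Korn's inequalities.** We have $\|w\|_1\lesssim\|e(w)\|_0$ on $H^1_0(\Omega)$, and $\|w\|_{1,F}\lesssim\|e(w)\|_{0,F}$ if $w=0$ on $\Gamma$. In the solid, $\|w\|_{1,S}\lesssim\|e(w)\|_{0,S}+\|w\|_{L^2(\Sigma)}$, and the last term may be replaced by $\|w\|_{0,S}$. If the mean of $\nabla w$ over $\Omega_S$ is symmetric, then $\|\nabla w\|_{0,S}\lesssim\|e(w)\|_{0,S}$.

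**(F2) The divergence equation** [6]. The divergence has a bounded right inverse from the mean-free functions in $L^2(\Omega_F)$ to $H^1_0(\Omega_F)$. There is also a linear map $L$, bounded from $H^j(\Omega_F)$ to $H^{j+1}(\Omega)\cap H_0^1(\Omega)$ for $j=0,2$, with $\operatorname{div}Lg=g$ in $\Omega_F$. To obtain $L$, extend $g$, correct its mean inside $\Omega_S$, and solve a Stokes problem in $\Omega$.

**(F3) Elliptic regularity** [1, 6, 21]. The $H^1$- and $H^3$-estimates hold for the Lamé and Stokes systems with a Dirichlet or a traction condition on each boundary component. A coercive transmission problem with piecewise constant, possibly complex, coefficients and data in $\mathcal Z$ has its solution in $\mathcal Y$. The latter follows by tangential difference quotients. The same proof applies under the constraint $\operatorname{div}w=0$ in $\Omega_F$, with the pressure controlled by (F2).

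**(F4) Interpolation.** For Hilbert-valued functions on an interval $I$ of length at least one,
$$\|\partial_t^jg\|_{L^2(I)}\lesssim\|g\|_{L^2(I)}^{1-j/l}\|g\|_{H^l(I)}^{j/l},\qquad0\le j\le l,$$
with a constant independent of $I$.

The first lemma concerns the linearization without inertia. Put $B=\phi_F''(1)$, so that $B=0$ in case (I), and define
$$a(w,\psi)=\int_{\Omega_S}(\mathbb C\nabla w:\nabla\psi+w\cdot\psi)+B\int_{\Omega_F}\operatorname{div}w\operatorname{div}\psi,\qquad b(w,\psi)=\int_{\Omega_F}\mathbb De(w):e(\psi).$$

**Lemma 4.1 (Relaxation in $H^3$).** *Let $w\in C^1([0,T];\mathcal Y)$ and $f\in C([0,T];\mathcal Z)$ satisfy*
$$a(w,\psi)+b(\partial_tw,\psi)-\int_{\Omega_F}q\operatorname{div}\psi=\langle f,\psi\rangle\qquad\text{for all }\psi\in H^1_0(\Omega;\mathbb R^d).$$
*In case (C), let $q=0$ and $\mathfrak f=\|f\|_{\mathcal Z}$. In case (I), let $q\in C([0,T];H^2(\Omega_F))$, $g=\operatorname{div}w|_{\Omega_F}$ and $\mathfrak f=\|f\|_{\mathcal Z}+\|g\|_{2,F}+\|\partial_tg\|_{2,F}$. Then, with constants independent of $T$,*
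$$\|w\|_{3,S}+\|\operatorname{div}w\|_{2,F}+\|\partial_tw\|_{3,F}+\|q\|_{2,F}\lesssim e^{-ct}\|w(0)\|_3+\mathfrak f(t)+\int_0^te^{-c(t-\tau)}\mathfrak f(\tau)\,d\tau.$$

*Proof.* In case (I) we subtract $Lg$ from $w$, and so we may assume $g=0$. Let $\mathcal V$ be $H^1_0(\Omega;\mathbb R^d)$ in case (C), and its subspace of fields solenoidal in $\Omega_F$ in case (I). Let $\mathcal X$ consist of the restrictions to $\Omega_F$ of elements of $\mathcal V\cap\mathcal Y$, with the $H^3$-norm.

For $z\in\mathcal X$, let $\hat z\in\mathcal Y$ be the extension of $z$ with $a(\hat z,\psi)=0$ for all $\psi\in H^1_0(\Omega_S)$. Then $a(\hat z,\psi)$ depends only on $\psi|_{\Omega_F}$, and we define $Az\in\mathcal X$ by
$$b(Az,\psi)=a(\hat z,\psi)\qquad\text{for all }\psi\in\mathcal V.$$
This is a Lamé or Stokes problem with prescribed traction on $\Sigma$. By (F3), $A$ is a bounded operator on $\mathcal X$.

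*The spectrum of $A$ lies in $[0,\infty)$.* Let $\zeta=|\zeta|e^{i\vartheta}\ne0$ with $|\vartheta|<\pi$. The equation $(\zeta+A)z=z'$ is the transmission problem $a(\hat z,\psi)+\zeta b(z,\psi)=b(z',\psi)$. The real part of the quadratic form $e^{-i\vartheta/2}(a+\zeta b)$ equals $\cos(\vartheta/2)(a+|\zeta|b)$, which is coercive by (F1). The Lax–Milgram lemma and (F3) show that $\zeta+A$ is invertible on the complexification of $\mathcal X$.

*There is a gap at zero.* Let $\mathcal N=\{z\in\mathcal X:\ z|_\Sigma=0,\ \operatorname{div}z=0\}$. The $b$-orthogonal projection $\Pi$ onto $\mathcal N$ is given by a Stokes–Dirichlet problem, so it is bounded on $\mathcal X$. Moreover $A\Pi=\Pi A=0$.

Let $z\in\ker\Pi$. Then $z$ solves a homogeneous Stokes system with prescribed divergence and boundary values, so
$$\|z\|_{j,F}\lesssim\|\hat z\|_{j,S}+\|\operatorname{div}z\|_{j-1,F},\qquad j=1,3.\tag{4.2}$$
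The case $j=1$ gives
$$a(\hat z,\hat z)=b(Az,z)\lesssim\|Az\|_{1,F}\,a(\hat z,\hat z)^{1/2}.$$
Next, for all $\psi\in H^1_0(\Omega)$,
$$\int_{\Omega_S}(\mathbb C\nabla\hat z:\nabla\psi+\hat z\cdot\psi)+\int_{\Omega_F}\varpi\operatorname{div}\psi=b(Az,\psi),$$
where $\varpi=B\operatorname{div}z$ in case (C), and $\varpi$ is a Lagrange multiplier in case (I). The choice $\psi=L\varpi$ bounds $\|\varpi\|_{0,F}$ by $\|Az\|_{1,F}$. Since $\nabla\varpi=\operatorname{div}\mathbb De(Az)$, we obtain $\|\varpi\|_{2,F}\lesssim\|Az\|_{3,F}$.

The traction problem in $\Omega_S$ now gives $\|\hat z\|_{3,S}\lesssim\|Az\|_{3,F}$. By (4.2), $\|z\|_{3,F}\lesssim\|Az\|_{3,F}$.

Thus zero is not an approximate eigenvalue of $A|_{\ker\Pi}$. The spectrum of this operator is real, so all its points are boundary points and hence approximate eigenvalues. It therefore lies in $(0,\infty)$. Since $A$ is bounded, the spectral mapping theorem yields
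$$\|e^{-tA}(1-\Pi)\|\lesssim e^{-ct}.$$

*Conclusion.* Put $z=w|_{\Omega_F}$. The Dirichlet problem in the solid gives $\|w-\hat z\|_{3,S}\lesssim\mathfrak f$. Consequently $\partial_tz+Az=\tilde f$ with $\|\tilde f\|_{3,F}\lesssim\mathfrak f$. The quantities $\hat z|_{\Omega_S}$, $\operatorname{div}z$ and $Az$ depend only on $(1-\Pi)z$, which Duhamel's formula estimates as claimed. Finally, $q$ is bounded from the equation in the same way as $\varpi$. ∎

The second lemma recovers the motion of the solid from the interface. It allows the normal traction to contain an unknown function of time.

**Lemma 4.2 (Observation from the interface).** *Let $V\in C_c^\infty(\mathbb R;H^3(\Omega_S;\mathbb R^d))$ and $q\in C_c^\infty(\mathbb R)$, with $q=0$ in case (C). Put*
$$h=\varrho_S\partial_t^2V-\operatorname{div}\mathbb C\nabla V\ \text{ in }\Omega_S,\qquad g=(\mathbb C\nabla V)n+qn\ \text{ on }\Sigma.$$
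*Then, with a constant independent of the supports,*
$$\|V\|_{H^1(\mathbb R;H^1(\Omega_S))}\lesssim\sum_{j=0}^{M+2}\Big(\|\partial_t^jh\|_{L^2(\mathbb R\times\Omega_S)}+\|\partial_t^jg\|_{L^2(\mathbb R\times\Sigma)}+\|\partial_t^jV\|_{L^2(\mathbb R;H^1(\Sigma))}\Big).$$

*Proof.* Denote the right-hand side by $\mathfrak R$. We first show that $\|q'\|_{L^2}\lesssim\mathfrak R$ in case (I).

Let $c_p$ be the speed of longitudinal waves. For $|\mathbf k|=|\omega|/c_p$, the field $\Psi=i\mathbf k\,e^{i(\mathbf k\cdot X-\omega t)}$ solves $\varrho_S\partial_t^2\Psi=\operatorname{div}\mathbb C\nabla\Psi$. Green's formula gives
$$\iint h\cdot\Psi=\iint_{\mathbb R\times\Sigma}V\cdot(\mathbb C\nabla\Psi)n-g\cdot\Psi+q\,n\cdot\Psi.$$
Moreover,
$$\int_\Sigma n\cdot\Psi=-|\mathbf k|^2e^{-i\omega t}\int_{\Omega_S}e^{i\mathbf k\cdot X}dX.$$
For each $\omega$, choose $\mathbf k$ attaining the maximum in (3.4). With hats now denoting Fourier transforms in time, we obtain
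$$|\omega\hat q(\omega)|\lesssim(1+|\omega|)^M\big(\|\hat h(\omega)\|_{0,S}+\|\hat g(\omega)\|_{L^2(\Sigma)}+|\omega|\,\|\hat V(\omega)\|_{L^2(\Sigma)}\big).$$
Plancherel's theorem proves the claim.

Now put $W=\partial_tV$ and multiply its equation by $(X\cdot\nabla)W+\frac{d-1}2W$. Integration by parts gives
$$\frac12\iint\varrho_S|\partial_tW|^2+\mathbb C\nabla W:\nabla W\le C\int\|\partial_th\|_{0,S}\|W\|_{1,S}\,dt+C\iint_{\mathbb R\times\Sigma}|W|^2+|\partial_tW|^2+|\nabla W|^2.$$
The matrix $\mathbf b\mapsto\mathbb C(\mathbf b\otimes n)n$ is positive definite. On $\Sigma$, the full gradient $\nabla W$ is therefore controlled by the tangential gradient and the traction $\partial_tg-q'n$. With (F1), we conclude that $W$ in $L^2(\mathbb R;H^1)$ and $\partial_tW$ in $L^2(\mathbb R;L^2)$ are bounded by $C\mathfrak R$.

Finally, the Dirichlet problem in the solid gives
$$\|V\|_{1,S}\lesssim\|\partial_t^2V\|_{0,S}+\|h\|_{0,S}+\|V\|_{H^{1}(\Sigma)}.\qquad∎$$

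**Definition 4.3 (Strong solutions and compatible data).** A *strong solution* on $[0,T]$ is a pair $u\in C^2([0,T];\mathcal Y)$, $p\in C^1([0,T];H^2(\Omega_F))$ with $\det\nabla y>0$ that satisfies (3.1), (3.2), and (C) or (I).

Initial data $U_0,U_1\in\mathcal Y$ are *compatible of order $N$* if there are $U_2,\dots,U_{N+3}\in\mathcal Y$ and $\pi_0,\dots,\pi_{N+3}\in H^2(\Omega_F)$ with the following property. The polynomials
$$U(t)=\sum_j\frac{t^j}{j!}U_j,\qquad\pi(t)=\sum_j\frac{t^j}{j!}\pi_j$$
satisfy (3.2) up to $O(t^{N+2})$ in $\mathcal Z$, and (C) or (I) up to $O(t^{N+3})$ in $H^2(\Omega_F)$. The *size* of the data is
$$\eta=\sum_j\big(\|U_j\|_3+\|\pi_j\|_{2,F}\big).$$

These are the usual conditions, necessary for a solution to be correspondingly smooth in time at $t=0$. For instance, all small smooth data supported inside $\Omega_S$ are compatible of every order. In case (C) the same holds for data supported away from $\Sigma\cup\Gamma$. In these examples, $\eta$ is controlled by a Sobolev norm of $(U_0,U_1)$.

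**Theorem 4.4 (Global existence and asymptotic stability).** *Assume (4.1) and let $\beta>0$. There are $N\in\mathbb N$ and $\eta_*,C>0$ such that, for all data compatible of order $N$ and of size $\eta\le\eta_*$:*

*(i) There is a strong solution on $[0,\infty)$ with $u(0)=U_0$ and $\partial_tu(0)=U_1$. It is the only strong solution with these data on any interval $[0,T]$.*

*(ii) It satisfies the energy balance (3.3), the bound $\|u(t)\|_3\le C\eta$, and*
$$\|\partial_tu(t)\|_3+\|\partial_t^2u(t)\|_3+\|p(t)\|_{2,F}\le C\eta(1+t)^{-\beta}.$$

*(iii) There is a deformation $y_\infty$ with $\|y(t)-y_\infty\|_3\le C\eta(1+t)^{-\beta}$. It is a rigid motion on $\Omega_S$, and $\det\nabla y_\infty=1$ on $\Omega_F$.*

*Proof.* Put $\alpha=\max(\beta+2,10)$. The parameters are chosen in this order: a large even integer $N$, a constant $K\ge1$, and then $\eta_*$, with $K\eta_*\le1$. Implicit constants may depend on $\alpha$ and $N$. They do not depend on $K$, on $\eta$, or on the parameters $T$ and $\varepsilon$ introduced below. We may assume $\eta>0$. The proof has seven steps.

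*Step 1: a regularized inertia.* Fix $T\ge4$ and $0<\varepsilon\le(1+T)^{-\alpha-1}$. Write $u_k=\partial_t^ku$, and likewise $p_k$ and $m_k$. We replace (3.2) by
$$\int_\Omega\varrho_Rm_2\cdot\psi+P:\nabla\psi=\int_\Omega f\cdot\psi,\qquad(1+\varepsilon\partial_t)^2m=u,\tag{4.3}$$
keeping (3.1) and (C) or (I).

The initial values and the force $f$ are chosen so as to preserve compatibility. Let $m^*$ be the polynomial solution of $(1+\varepsilon\partial_t)^2m^*=U$. Then $m^*-U$ has coefficients of size $O(\varepsilon\eta)$ in $\mathcal Y$. Put
$$f=\chi(t)\varrho_R\,\partial_t^2(m^*-U),$$
where $\chi$ is smooth, equals one near $t=0$, and vanishes for $t\ge1$. We prescribe $u(0)=U_0$, $m(0)=m^*(0)$ and $m_1(0)=\partial_tm^*(0)$.

As long as $\|u\|_3$ is small, (4.3) is a smooth ordinary differential equation for the state
$$(u|_{\Omega_F},m,m_1)\in\{z\in H^3(\Omega_F):z|_\Gamma=0\}\times\mathcal Y\times\mathcal Y.$$
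Indeed, $m_2=\varepsilon^{-2}(u-m-2\varepsilon m_1)$, so in the solid (4.3) is a nonlinear Dirichlet problem for $u$. Its linearization is
$$\varepsilon^{-2}\varrho_S-\operatorname{div}(\varphi_S''(\nabla y)\nabla\,\cdot\,).$$
This is an isomorphism $H^3\cap H^1_0\to H^1$ by coercivity, (F3) and the method of continuity. The smallness needed here is independent of $\varepsilon$. The implicit function theorem thus expresses $u|_{\Omega_S}$ locally as a smooth function of the state and of time.

Then $u_1|_{\Omega_F}$, and $p$ in case (I), are determined by a small perturbation of a Lamé or Stokes traction problem. In case (I) we impose $\operatorname{Cof}\nabla y:\nabla u_1=0$, which propagates $\det\nabla y=1$.

We obtain a local solution that is $C^\infty$ in time. The triple $(U,\pi,m^*)$ solves the same system up to $O(t^{N+2})$. Hence $u-U$, $p-\pi$ and $m_2-\partial_t^2m^*$ are $O(t^{N+2})$. All initial time derivatives used below are therefore $O(\eta)$, uniformly in $\varepsilon$.

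The regularization is dissipative. With $\mathscr K_k=\frac12\int_\Omega\varrho_R(|m_{k+1}|^2+\varepsilon^2|m_{k+2}|^2)$, we have
$$\int_\Omega\varrho_Rm_{k+2}\cdot u_{k+1}=\frac{d}{dt}\mathscr K_k+2\varepsilon\int_\Omega\varrho_R|m_{k+2}|^2.\tag{4.4}$$
In particular, by (F1), the energy $E=\mathscr K_0+\mathscr W$ satisfies
$$\frac{dE}{dt}+c\|u_1\|_{1,F}^2\le\int_\Omega f\cdot u_1.\tag{4.5}$$
The right-hand side vanishes for $t\ge1$.

*Step 2: the bootstrap and two static estimates.* Put $N_0=N/2+1$ and
$$Y_j=\sum_{k=1}^j\big(\|u_k\|_3+\|u_{k+1}\|_{3,F}\big)+\sum_{k=0}^j\|p_k\|_{2,F}.$$
We assume that on some interval $[0,T']\subset[0,T]$
$$Y_{N_0}(t)\le\sqrt\eta\,(1+t)^{-2},\qquad E(t)^{1/2}\le K\eta\,(1+t)^{-\alpha}.\tag{4.6}$$
Then $\|u\|_3+Y_{N_0}\le\delta:=3\sqrt\eta$, and terms with a factor $\delta$ can be absorbed. By (4.1b) and (4.1d),
$$\mathscr W\simeq\|\nabla y^\top\nabla y-\mathbb I\|_{0,S}^2+\|\det\nabla y-1\|_{0,F}^2.\tag{4.7}$$

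First, we have the pressure estimate
$$\|p\|_{0,F}\lesssim\mathscr W^{1/2}+\|u_1\|_{1,F}+\|m_2\|_0+\|f\|_0.\tag{4.8}$$
In case (C) this follows from (4.7). In case (I), test (4.3) by $Lp$.

Second, let $Q=Q(t)\in\mathrm{SO}(d)$ be the polar factor of the mean of $\nabla y$ over $\Omega_S$, and put $G=Q^\top\nabla y-\mathbb I$. Then $|Q-\mathbb I|+|G|\lesssim\delta$, and the mean of $G$ is symmetric. Since $\nabla y^\top\nabla y-\mathbb I=2\,\mathrm{sym}\,G+G^\top G$, (F1) gives
$$\|G\|_{0,S}^2\simeq\int_{\Omega_S}\varphi_S(\nabla y).\tag{4.9}$$
We claim that
$$\mathscr W^{1/2}\lesssim\|u_1\|_{1,F}+\|m_2\|_0\qquad\text{for }t\ge1.\tag{4.10}$$

To prove this, write $J=\det\nabla y$. In $\Omega_S$, let $\psi$ be $y-QX$ minus its mean. Using (F2), extend it to $\psi\in H^1_0(\Omega)$ so that $\operatorname{div}\psi=J-1+c_0$ in $\Omega_F$, with $c_0$ constant. Because $\int_\Omega(J-1)=0$, this constant is determined by
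$$c_0|\Omega_F|=\int_{\Omega_S}\big(\det(\mathbb I+G)-1-\operatorname{tr}(QG)\big)=O(\delta\|G\|_{0,S}).$$
The extension can be chosen with $\|\psi\|_1\lesssim\mathscr W^{1/2}$.

By frame indifference and (F1),
$$\int_{\Omega_S}P:\nabla\psi=\int_{\Omega_S}\varphi_S'(\mathbb I+G):G\ge c\|G\|_{0,S}^2.$$
In the fluid,
$$-\int_{\Omega_F}p\operatorname{Cof}\nabla y:\nabla\psi\ge c\|J-1\|_{0,F}^2-C\delta\|p\|_{0,F}\mathscr W^{1/2}.$$
Testing (4.3) by $\psi$ and using (4.8) proves (4.10).

*Step 3: the high-order energy stays bounded.* Put
$$\mathscr H=\mathscr W+\sum_{k=0}^N\mathscr K_k+\sum_{k=1}^N\|u_k\|_1^2,\qquad\mathscr D=\sum_{k=1}^{N+1}\|u_k\|_{1,F}^2,$$
and define the function
$$S=\sum_{k=1}^N|\nabla u_k|+1_{\Omega_F}\sum_{k=0}^{N-1}|p_k|.$$
We have
$$\|S\|_0\lesssim\mathscr H^{1/2}+\eta.\tag{4.11}$$
In case (C) this follows from the pressure law. In case (I), use (4.8), and for $1\le k\le N-1$ test the $k$-times differentiated equation (4.3) by $Lp_k$. Only $m_{k+2}$, $u_1,\dots,u_{k+1}$, the force, and lower derivatives of $p$ occur in the resulting bound.

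Let $\varphi_R$ be $\varphi_S$ in the solid and $\phi_F\circ\det$ in the fluid, and put $\mathbb C_t=\varphi_R''(\nabla y)$. For $1\le k\le N$,
$$\partial_t^kP=\mathbb C_t\nabla u_k+R_k+1_{\Omega_F}\big(\mathbb V(\nabla y)\nabla u_{k+1}-p_k\operatorname{Cof}\nabla y+R_k'\big).$$
Here $R_k=\partial_t^k\varphi_R'(\nabla y)-\mathbb C_t\nabla u_k$, and the term with $p_k$ is present only in case (I).

Every term of $R_k$, $\partial_tR_k$ and $R_k'$ is a bounded function times a product of at least two factors $\nabla u_i$ ($1\le i\le k$) or $p_i$ ($0\le i<k$). The total order of the product is at most $k+1$. All factors except one thus have order at most $N_0$ and are bounded in $L^\infty$ by $CY_{N_0}$. Hence
$$|R_k|+|\partial_tR_k|+|R_k'|\lesssim Y_{N_0}S.$$
In case (I), put $g_k=\operatorname{Cof}\nabla y:\nabla u_{k+1}$. Differentiating $\det\nabla y=1$ a total of $k+1$ and $k+2$ times gives, in the same way,
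$$|g_k|\lesssim Y_{N_0}S,\qquad|\partial_tg_k|\lesssim Y_{N_0}(S+|\nabla u_{k+1}|).$$
In case (C), put $g_k=0$.

Test the $k$-times differentiated equation by $u_{k+1}$ and use (4.4). In the terms with $R_k$, $p_kg_k$ and $f$, integrate by parts in time. This yields
$$\frac{d}{dt}\Big[\mathscr K_k+\int_\Omega\big(\tfrac12\mathbb C_t\nabla u_k+R_k\big):\nabla u_k-\int_{\Omega_F}p_{k-1}g_k-\int_\Omega\partial_t^kf\cdot u_k\Big]+c\|u_{k+1}\|_{1,F}^2$$
$$\le CY_{N_0}\|S\|_0\big(\|S\|_0+\mathscr D^{1/2}\big)+C\|\partial_t^{k+1}f\|_0\|u_k\|_0.$$

For coercivity we use two bounds:
$$\int_\Omega\mathbb C_t\nabla u_k:\nabla u_k\ge c\|e(u_k)\|_{0,S}^2-C\delta\|u_k\|_1^2,\qquad\|u_k(t)\|_{1,F}^2\lesssim\eta^2+\int_0^t\mathscr D.$$
Together with (F1), they control $\|u_k\|_1^2$.

Integrate in time, sum over $k$, and add (4.5). By (4.6), $Y_{N_0}$ is $O(\delta)$ in $L^1\cap L^\infty(0,T')$. Thus $\Lambda=\sup\mathscr H+\int_0^{T'}\mathscr D$ satisfies $\Lambda\lesssim\eta^2+\delta\Lambda+\eta\Lambda^{1/2}$. Therefore
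$$\sup_{[0,T']}\Big(E^{1/2}+\sum_{k=1}^N\|u_k\|_1+\sum_{k=0}^{N-1}\|p_k\|_{0,F}\Big)\lesssim\eta.\tag{4.12}$$

*Step 4: decay of the energy implies decay in $H^3$.* Let $t\ge2$ and $I=[t-1,t]$. By (4.5) and (4.6),
$$\|u_1\|_{L^2(I;H^1(\Omega_F))}\lesssim K\eta t^{-\alpha}.$$
By (4.7), the strain $\mathcal C=\nabla y^\top\nabla y-\mathbb I$ obeys the same bound in $L^2(I;L^2(\Omega_S))$. Its first $N$ time derivatives are $O(\eta)$ in that space, by (4.12).

Apply (F4) to $\mathcal C$, and use $\partial_t\mathcal C=2e(u_1)+O(\delta|\nabla u_1|)$ and (F1). This gives
$$\|u_1\|_{L^2(I;H^1(\Omega))}\lesssim K\eta t^{-\alpha(1-1/N)}.$$
A second application of (F4), now to $u_1$, and the embedding $H^1(I)\subset L^\infty(I)$ yield
$$\|u_k(t)\|_1+\|m_k(t)\|_1\lesssim K\eta(1+t)^{-\alpha(1-(k+1)/N)},\qquad1\le k\le N-1.\tag{4.13}$$
For $t\le2$, the bound on $u_k$ is just (4.12). The bound on $m_k$ follows from
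$$m_k(t)=\int_0^t\varepsilon^{-2}\tau e^{-\tau/\varepsilon}u_k(t-\tau)\,d\tau+O\big(\eta(1+t/\varepsilon)e^{-t/\varepsilon}\big).$$
This formula, (4.12), and $u_k-m_k=2\varepsilon m_{k+1}+\varepsilon^2m_{k+2}$ also give
$$\|u_k-m_k\|_1\lesssim\varepsilon\eta\le\eta(1+T)^{-\alpha-1},\qquad1\le k\le N-2.\tag{4.14}$$

Now fix $1\le j\le N_0$. For $1\le k\le j$, differentiate (4.3) $k$ times and move the variable parts of the coefficients to the right-hand side. Then $w=u_k$, with $q=p_k$ in case (I), satisfies the hypotheses of Lemma 4.1. Since $H^2$ is an algebra,
$$\mathfrak f\lesssim\|m_{k+2}\|_1+\|u_k\|_1+\|\partial_t^kf\|_1+\delta Y_j.$$
In case (I), the bounds on $g=\operatorname{div}u_k$ and $\partial_tg$ come from the differentiated constraint.

Lemma 4.1 controls all of $Y_j$ except $\|u_1\|_{3,F}$, $\|p\|_{2,F}$ and, in case (C), the derivatives of $p$. The latter are bounded through the pressure law. For the first two, we read the undifferentiated fluid equation as a Stokes–Dirichlet problem. Since $\operatorname{div}(p\operatorname{Cof}\nabla y)=(\operatorname{Cof}\nabla y)\nabla p$, (F3) gives
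$$\|u_1\|_{3,F}+\|\nabla p\|_{1,F}\lesssim\|u_1\|_{3,S}+\|\operatorname{div}u_1\|_{2,F}+\|m_2\|_1+\|f\|_1.$$
The remaining norm $\|p\|_{0,F}$ is bounded by (4.8).

Convolution with $e^{-ct}$ preserves polynomially weighted supremum norms. Taking such a norm, absorbing $\delta Y_j$ and using (4.13), we obtain
$$Y_j(t)\lesssim K\eta(1+t)^{-\alpha(1-(j+3)/N)},\qquad1\le j\le N_0.\tag{4.15}$$
For $N\ge16$ the decay exponent is at least $\alpha/4>2$. Hence the first inequality in (4.6) improves by a factor $CK\sqrt\eta$.

*Step 5: improved decay of the energy.* Fix $t\in[4,T']$, put $I=[t/2,t]$, and let $l=M+5$. We say that a function on $I$ is *of order* $\gamma$ if its root mean square over $I$ is at most
$$CK\eta\,t^{-\gamma+\sigma}.$$
Here $\sigma$ stands for finitely many losses arising from (F4) and (4.15). Each of them tends to zero as $N\to\infty$ with $\alpha$ and $l$ fixed. We choose $N$ so large that $l\le N_0$ and all these losses are at most $1/8$. By (4.15), $Y_l$ is of order $\alpha$.

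*The fluid.* By (4.5), $\int_I\|u_1\|_{1,F}^2\lesssim E(t/2)$. Dividing by the length of $I$ shows that $\|u_1\|_{1,F}$ is of order $\alpha+\frac12$. This gain is the source of the improvement. By (F4) and (4.12), $\|u_k\|_{1,F}$ is of order $\alpha+\frac12$ for $1\le k\le l$.

In case (I), let $\bar p$ be the mean of $p$ over $\Omega_F$, and put $p^\circ=p-\bar p$. Test (4.3) by $\psi\in H^1_0(\Omega_F)$ with $\operatorname{div}\psi=p^\circ$. The constant $\bar p$ drops out by Piola's identity, so
$$\|p^\circ\|_{0,F}\lesssim\|u_1\|_{1,F}+\|m_2\|_{0,F}.$$
In case (C), put $\bar p=0$ and $p^\circ=p$; then $|\partial_tp^\circ|\lesssim|\nabla u_1|$. In both cases, (4.14), (4.12) and (F4) show that $\|\partial_t^kp^\circ\|_{0,F}$ is of order $\alpha+\frac12$ for $1\le k\le l$.

Now use the trace inequality $\|g\|_{L^2(\Sigma)}^2\lesssim\|g\|_{0,F}\|g\|_{1,F}$, and bound the second factor by $Y_l$. For $1\le k\le l$,
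$$\text{the traces from }\Omega_F\text{ of }u_k,\ \nabla u_k,\ \partial_t^kp^\circ\text{ are of order }\alpha+\tfrac14\text{ in }L^2(\Sigma).\tag{4.16}$$

*The solid.* Freeze the rotation $Q=Q(t)$ from Step 2. For $\tau\in I$, put $G(\tau)=Q^\top\nabla y(\tau)-\mathbb I$. By (4.9) and integration of (4.15) in time, $\|G(\tau)\|_{0,S}\lesssim t^{2-\alpha}\le t^{-8}$. Also $\|G(\tau)\|_{2,S}\lesssim1$. Interpolation and the embedding $H^{7/4}\subset L^\infty\cap W^{1,4}$ give
$$\|G(\tau)\|_{L^\infty(\Omega_S)\cap W^{1,4}(\Omega_S)}\lesssim t^{-1}.\tag{4.17}$$

By frame indifference, $w=Q^\top u_1$ satisfies in $\Omega_S$
$$\varrho_S\partial_t^2w-\operatorname{div}\mathbb C\nabla w=\operatorname{div}\big((\varphi_S''(\mathbb I+G)-\mathbb C)\nabla w\big)+\varrho_SQ^\top(u_3-m_3).$$
The right-hand side and its first $M+2$ time derivatives are of order $\alpha+1$ in $L^2(\Omega_S)$. For the last term this is (4.14). Every other term is bounded by $t^{-1}Y_l$ or by $Y_l^2$, and $Y_l\le t^{-2}$ up to a constant by (4.6).

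The vector $(\operatorname{Cof}\nabla y)n$ involves only tangential derivatives, so it is continuous across $\Sigma$. The traction balance therefore reads
$$\varphi_S'(\mathbb I+G)n=-\bar p\operatorname{Cof}(\mathbb I+G)n+Q^\top\big(\mathbb V(\nabla y)\nabla u_1-p^\circ\operatorname{Cof}\nabla y\big)n.$$
The last bracket is evaluated on the fluid side. Differentiating in time, we find
$$(\mathbb C\nabla w)n=-(\partial_t\bar p)\,n+r.$$
Each term of $r$ and of its first $M+2$ time derivatives is bounded by a trace in (4.16), by $t^{-1}Y_l$, or by $Y_l^2$. All these terms are thus of order $\alpha+\frac14$ in $L^2(\Sigma)$.

Choose a smooth $\zeta$ supported in the interior of $I$, equal to one on $I'=[2t/3,5t/6]$, with $|\zeta^{(j)}|\lesssim t^{-j}$. Apply Lemma 4.2 to $V=\zeta w$ and $q=\zeta\,\partial_t\bar p$. The commutator $2\zeta'\partial_tw+\zeta''w$ and its time derivatives are of order $\alpha+1$. The trace of $V$ in $H^1(\Sigma)$ and its time derivatives are covered by (4.16).

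We conclude that $\|u_1\|_{1,S}+\|u_2\|_{1,S}$ is of order $\alpha+\frac14$ on $I'$. The same holds in the fluid. By (4.10) and (4.14), $E^{1/2}$ is of order $\alpha+\frac14$ on $I'$. Since $E$ is nonincreasing on $[1,T']$,
$$E(t)^{1/2}\le C_1K\eta(1+t)^{-\alpha-1/8}\qquad\text{for }4\le t\le T',\tag{4.18}$$
with $C_1$ independent of $K$.

*Step 6: continuation and the limit $\varepsilon\to0$.* Choose $t_0\ge4$ with $C_1(1+t_0)^{-1/8}\le\frac12$. By (4.12), we can next choose $K$ so large that
$$E(t)^{1/2}\le\tfrac12K\eta(1+t)^{-\alpha}\qquad\text{for }t\le t_0.$$
Finally choose $\eta_*$ small enough for all the absorptions above, and so that $CK\sqrt{\eta_*}\le\frac12$ in Step 4. Then both inequalities in (4.6) hold strictly at $t=0$, and they improve by a factor $\frac12$ on any interval on which they hold.

Under (4.6), the state of the ordinary differential equation has a bounded derivative. It thus has a limit at the end of the interval of existence, at which $\|u\|_3$ is still small, and the solution can be continued. Hence the solution of (4.3) exists on $[0,T]$ and satisfies (4.6) and (4.15) there.

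Let $T\to\infty$ and $\varepsilon\to0$, with $\varepsilon\le(1+T)^{-\alpha-1}$. On bounded time intervals, $u$ is bounded in $W^{N_0,\infty}(\mathcal Y)$ and $p$ in $W^{N_0,\infty}(H^2(\Omega_F))$. By the Arzelà–Ascoli theorem, along a subsequence $\nabla u$, $\nabla u_1$ and $p$ converge uniformly on each phase, locally in time. Also $f\to0$, and $m_2-u_2\to0$ by (4.14). The limit is a strong solution with the prescribed data, and testing by $\partial_tu$ gives (3.3).

The bound $Y_2\lesssim K\eta(1+t)^{1-\alpha}$ from (4.15) passes to the limit. It gives (ii) and, after integration in time, the convergence in (iii). Since $\mathscr W(t)\to0$, (4.7) shows that $\nabla y_\infty$ is a rotation everywhere in $\Omega_S$ and that $\det\nabla y_\infty=1$ in $\Omega_F$. The argument leading to (4.9) shows that this rotation is constant.

*Step 7: uniqueness.* Let $(u',p')$ be another strong solution that coincides with $(u,p)$ up to some time. We shift that time to zero. For a short time, $\|u'\|_3\le2\delta$. Put $w=u-u'$ and
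$$H(t)=\sup_{[0,t]}\big(\|\partial_tw\|_0^2+\|w\|_1^2\big)+\int_0^t\|\partial_tw\|_{1,F}^2.$$

The elastic stresses differ by $\bar{\mathbb C}\nabla w$, where $\bar{\mathbb C}=\int_0^1\varphi_R''(\nabla y'+s\nabla w)\,ds$. This tensor is symmetric, Lipschitz in time, and within $O(\delta)$ of $\varphi_R''(\mathbb I)$. The viscous stresses differ by $\mathbb V(\nabla y)\nabla\partial_tw+O(|\nabla w|)$.

In case (I), put $q=p-p'$. The pressure terms differ by $-q\operatorname{Cof}\nabla y+O(|\nabla w|)$. Subtracting the two constraints shows that $g=\operatorname{Cof}\nabla y:\nabla\partial_tw$ satisfies
$$|g|\lesssim|\nabla w|,\qquad|\partial_tg|\lesssim|\nabla w|+|\nabla\partial_tw|.$$
Let $\tilde q=\int_0^tq$. Integrating the difference equation in time and testing by $L\tilde q(t)$ gives $\|\tilde q\|_{0,F}\lesssim H^{1/2}$ for small $t$.

Now test the difference equation by $\partial_tw$, writing $qg=\partial_t(\tilde qg)-\tilde q\,\partial_tg$ in case (I). With (F1) and $\|w\|_{1,F}^2\le tH$, we obtain
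$$H\le C\delta H+C't^{1/2}H.$$
Here $C'$ may depend on the second solution, but $C$ does not. Hence $H=0$ for small $t$. The pressures then agree by (C), or by $\tilde q=0$ in case (I). The interval of coincidence is thus both open and closed, and the proof is complete. ∎

**Remark 4.5 (Eulerian form).** Since $\|u\|_3$ stays small, the return mapping $\xi=y^{-1}$, the velocity $v$ and the deformation gradient $F$ solve (2.1)–(2.3) for all time. The velocity is Lipschitz, and $\int_0^\infty\|\nabla v\|_\infty\,dt<\infty$. In [23] the corresponding bound on finite time intervals is supplied by the multipolar viscosity. Near equilibrium it follows from the ordinary viscosity of the fluid alone. In particular, the solid develops no shocks and never touches the wall.

**Remark 4.6 (What remains open).** The integer $N$ is large and has not been optimized. The proof gives no information on large data, nor on a body that sinks under gravity. For a ball in an incompressible fluid, Remark 3.2 rules out decay, but we do not decide whether all small solutions exist globally.
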